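\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\E}{\mathbf{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Str}{\operatorname{Str}}
\newcommand{\Sdet}{\operatorname{Sdet}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tb}{\tilde b}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bA}{\mathbb A}
\newcommand{\bD}{\mathbb D}
\newcommand{\sfl}{\mathsf l}
\newcommand{\sfr}{\mathsf r}
\newcommand{\lb}{\langle\beta\rangle}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

\begin{document}

\title{Local eigenvalue statistics of non-Hermitian random band matrices near the threshold}
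\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the local eigenvalue statistics of $N\times N$ non-Hermitian Gaussian band matrices with variance profile $(1-W^2\Delta)^{-1}$ in the critical regime $W\sim\sqrt N$. At every point $z$ of the open unit disk all correlation functions converge, and the limits depend only on $t=N/(2(1-|z|^2)W^2)$. Earlier local results at the threshold concerned either characteristic polynomials or block matrices. We also compute the critical pair correlation in closed form. It passes from the Ginibre form to the Poisson form as $t$ goes from $0$ to $\infty$. For every $t>0$ the variance of a smooth linear statistic on scale $R$ grows linearly in $R$, unlike in either limiting case.
\end{abstract}

\section{Introduction}\label{s:1}
Let $H$ be an $N\times N$ matrix with independent centered circular complex Gaussian entries satisfying
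\begin{equation}\label{J}
\E|H_{jl}|^2=J_{jl},\qquad J=(1-W^2\Delta)^{-1},
\end{equation}
where $\Delta$ is the Neumann Laplacian on $\{1,\dots,N\}$. This is the non-Hermitian random band matrix (RBM) of bandwidth $W$ studied by M.~and T.~Shcherbina \cite{SS25,SS26}.

Hermitian RBM are a standard model of the Anderson transition. Their crossover at $W\sim\sqrt N$ was predicted in \cite{FM}. The two sides are now understood in various models \cite{YY,ER,Dr,FZ}, and the critical process of a periodic block model was constructed in \cite{GR}.

For non-Hermitian RBM the global statement is the circular law; see \cite{H1}. The local results for the ensemble (\ref{J}) concern the second correlation function of characteristic polynomials, which serves as a proxy for the eigenvalues. It changes its behavior at $W\sim\sqrt N$ \cite{SS25}, and at the threshold it is given by the semigroup of a Legendre operator with a linear potential \cite{SS26}.

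The closest result on the eigenvalues themselves is due to Han \cite{H2}. For periodic block tridiagonal matrices he proves Ginibre statistics, Poisson statistics, and convergence to a critical process between the two. Its correlation functions are averages over matrix Brownian bridges; for two points the average involves an eight-dimensional ODE driven by the bridges. That proof rests on invariance under the unitary group of each block, which (\ref{J}) does not have.

Here we find the critical eigenvalue statistics of (\ref{J}). Fix $|z|<1$ and set
\[
u=1-|z|^2,\qquad t=\frac{N}{2uW^2}.
\]
Let $\rho_k^N$ be the $k$-point correlation function of the points $\sqrt N(\lambda_j-z)$, where $\lambda_j$ are the eigenvalues of $H$.

\begin{theorem}\label{t:1}
Let $N,W\to\infty$ so that $t$ stays in a compact subset of $(0,\infty)$. Then for every $k\ge1$, every compact $\mathcal C\subset\mathbb C^k$ and every $\varepsilon>0$,
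\[
\int_{\mathcal C}|\rho_k^N-\rho_k^t|\le CW^{-1/2+\varepsilon},
\]
where $\rho_k^t$ is defined in (\ref{rho}). The functions $\rho_k^t(\zeta)$ are continuous in $\zeta$ and $t\ge0$, and invariant under rigid motions of the plane. Moreover, $\rho_1^t=1/\pi$, and $\rho_k^0$ are the correlation functions of the Ginibre process.
\end{theorem}

The pair correlation can be computed explicitly. For $\sigma>0$ put
\begin{equation}\label{theta}
\bA_\pm=t\,\frac{d}{dm}\,m(1\pm m)\frac{d}{dm}-\sigma m,\qquad
\theta^\pm_x(\sigma)=\sigma\int(e^{x\bA_\pm}\mathbf 1)(m)\,dm .
\end{equation}
Here $m\in[0,\infty)$ for the sign $+$ and $m\in[0,1]$ for the sign $-$, and solutions are required to be bounded.

\begin{theorem}\label{t:2}
For $t\ge0$ and $\sigma=|\zeta_1-\zeta_2|^2>0$,
\begin{equation}\label{pair}
\pi^2\rho_2^t(\zeta_1,\zeta_2)=1+\int_0^1(1-x)\,(\partial_\sigma\sigma\partial_\sigma)^2\big[\theta_x^+(\sigma)\theta_x^-(\sigma)\big]\,dx .
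\end{equation}
\end{theorem}

In the variable $1-2m$, the operator $\bA_-$ is the operator of \cite{SS26}, up to an additive constant and the normalization of its two coefficients. So the proxy is exactly one factor in the eigenvalue correlation. The other factor is the same operator on the noncompact part of the real line.

\begin{theorem}\label{t:3}
(i) For fixed $\zeta_1\ne\zeta_2$ we have $\pi^2\rho_2^t=1+O(t^{-1}\log^2t)$ as $t\to\infty$.

(ii) Let $W=\kappa\sqrt N(1+o(1))$, $t=1/(2u\kappa^2)$, and let $\varphi\in C_c^\infty(\mathbb C)$ be real. Then
\[
\lim_{R\to\infty}\frac1R\lim_{N\to\infty}\operatorname{Var}\sum_j\varphi\Big(\frac{\sqrt N(\lambda_j-z)}{R}\Big)
=\frac{\sqrt t}{8\pi}\,\big\|(-\Delta_{\mathbb R^2})^{1/4}\varphi\big\|_2^2 .
\]
\end{theorem}

This variance stays bounded in $R$ for the Ginibre process and grows like $R^2$ for the Poisson process. Hence the critical statistics differ from both for every $t>0$, and they determine $t$. Part (ii) is a planar counterpart of the Altshuler--Shklovskii law \cite{AS}.

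The results have three limitations. The entries are Gaussian. We prove convergence of correlation functions, and do not address the associated moment problem. The Poisson limit is proved only for the pair correlation.

The proof builds $H$ along the band by a Brownian flow, under which a ratio of determinants obeys a closed equation. The main observation is that this ratio is bounded by $1$ \emph{deterministically} on the whole saddle manifold (see (\ref{le1})). This replaces the spectral analysis of a supersymmetric transfer operator. The last increment of the flow is a Ginibre matrix, to which we apply the Kac--Rice formula.

Several ideas come from earlier work. Kac--Rice formulas for non-Hermitian spectra are used in \cite{Fy,H2}, and conditioning on everything but a Ginibre component in \cite{MO}. Flows with compensating masses are familiar from \cite{vSW,YY}. Sigma models for non-Hermitian systems appear in \cite{CKKR}, and the zero-dimensional duality with Hermitian ensembles in \cite{CXLR}. Factorization into compact and noncompact partition functions was found for mean-field models in \cite{SV}. In Section \ref{s:4} we use Efetov's polar coordinates \cite{Ef} and a separation of variables related to that of \cite{SO}.

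Section \ref{s:2} defines the limit and the flow and gives the a priori estimates. Theorem \ref{t:1} is proved in Section \ref{s:3}, and Theorems \ref{t:2} and \ref{t:3} in Section \ref{s:4}.

Constants $c,C$ may change from line to line and do not depend on $N,W$. Throughout, $N\asymp W^2$ and $|\zeta_i|\le R_0$. Matrix norms are Hilbert--Schmidt unless marked ``op'', and $\lb=2+\|\beta\|$.

\section{Flow representation and preliminary estimates}\label{s:2}

\subsection{The limiting operator}
Supermatrices have format $(k|k)$, with blocks labelled bb, bf, fb, ff. The \emph{body} of an expression is its value when all Grassmann variables are zero. A bound on a Grassmann-valued quantity is a bound on each of its coefficients. We normalize $\int d\gamma\,d\tilde\gamma\,e^{-\Tr\gamma\tilde\gamma}=1$. Define constant coefficient operators by
\[
\Delta_\xi e^{\Str\xi L}=(\Str L^2)\,e^{\Str\xi L},\qquad
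\bD\,e^{\Str(AL+BL')}=(\Str LL')\,e^{\Str(AL+BL')}.
\]
Since $\Str1=0$, we have $\Delta_\xi\xi^2=0$.

Let $\mathcal M$ be the supermanifold of matrices
\[
Q=\sfl\,\sfr,\qquad \sfl=\mat{g^*}{0}{\tilde\chi g^*}{U},\qquad \sfr=\mat{g}{g\chi}{0}{1},
\]
with coordinates $P=g^*g>0$, $U\in U(k)$ and odd $\chi,\tilde\chi$. The flat Berezin measure is invariant under left and right multiplication. It equals $DQ=\Sdet Q^{-k}d\mu(P)\,dU\,d\chi\,d\tilde\chi$, where $d\mu$ and $dU$ are the invariant measures.

The Casimir operator $\Delta_Qf=\Delta_\xi f(Qe^\xi)|_{\xi=0}$ is the Laplacian of the metric
\[
\Str(Q^{-1}dQ)^2=\Tr(P^{-1}dP)^2-\Tr(U^{-1}dU)^2+2\Tr(P\,d\chi\,U^{-1}d\tilde\chi).
\]
The density $\Sdet Q^{-k}$ contributes to it only a multiple of the generator of $Q\mapsto aQ$. All our functions are \emph{scale invariant}, that is, killed by this generator. On them $\Delta_Q=\Delta_P+\Delta_U+\Delta_{\rm odd}$. The last term has constant coefficients in the variables $\omega=g\chi$, $\tilde\omega=U^{-1}\tilde\chi g^*$.

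Let $\hat\zeta=\diag(\zeta_1,\dots,\zeta_k)$. We call a pair
\begin{equation}\label{adm}
b=\mat{\beta}{\gamma}{0}{\beta'},\qquad \tb=\mat{\beta^*}{0}{\tilde\gamma}{\beta''}
\end{equation}
\emph{admissible} if $\gamma,\tilde\gamma$ are odd, $\beta$ has eigenvalues $\zeta_i$, and $\beta'$, $\beta''^*$ are unitarily conjugate to $\hat\zeta$. Then $(\sfr b\sfr^{-1},\sfl^{-1}\tb\,\sfl)$ is also admissible, with $\beta$ replaced by $g\beta g^{-1}$. Set
\begin{equation}\label{bbA}
\bA=\frac t2\Delta_Q-V,\qquad V=\Str(b\,Q^{-1}\tb\,Q).
\end{equation}
Let $g_x,U_x$ start from $1$ and solve $dg=\frac12\sqrt t\,d\mathsf B\circ g$ and $dU=i\sqrt t\,U\circ d\mathsf B'$, where $\mathsf B,\mathsf B'$ are independent standard Hermitian Brownian motions. Put $\beta_x=g_x\beta g_x^{-1}$.

\begin{lemma}\label{l:FK}
Let $b,\tb$ have the same bodies as an admissible pair, and let $t\le t_0$, $x\le1$. Consider smooth scale invariant functions whose invariant derivatives grow at most polynomially in $\|P\|+\|P^{-1}\|$. In this class $\partial_xf=\bA f$ has a unique solution $e^{x\bA}f$ with given initial value, and
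\begin{equation}\label{FK}
|(e^{x\bA}f)(1)|\le\lb^C\,\E\Big[L_x\,e^{-\frac12\int_0^x\|\beta_{x'}\|^2dx'}\,|f|(g_x,U_x)\Big].
\end{equation}
Here $f$ is expanded in $\omega,\tilde\omega$, and all moments of $L_x$ are bounded uniformly in $\beta$.

For $x>0$, the function $F_x=e^{x\bA}1$ and its derivatives at $Q=1$ are continuous in $t$ and decay faster than any power of $\lb$.
\end{lemma}

\textit{Proof.} Moving $g$ or $U$ at fixed $\chi,\tilde\chi$ acts on $\omega,\tilde\omega$ linearly, with constant coefficients. So $\bA$ generates $f\mapsto\E[\mathsf M_xf(g_x,U_x)]$, where $\mathsf M_x$ solves a linear stochastic equation on a finite-dimensional Grassmann algebra. Its noise coefficients are constant, and its drift is a constant matrix minus $V$.

If $b,\tb$ equal their bodies, then $V$ is $\|\beta_x\|^2+O(1)$ plus a bilinear form in $\omega,\tilde\omega$ with coefficients $O(\langle\beta_x\rangle^2)$. Choose a Hilbert norm in which multiplication by $\omega$ and $\tilde\omega$ is small. Then $\operatorname{Re}V\ge\frac12\|\beta_x\|^2-C$, and It\^o's formula bounds all moments of $\mathsf M_x\exp(\frac12\int\|\beta_{x'}\|^2)$.

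Nilpotent parts of $b,\tb$, and derivatives in the initial point or in the parameters, are handled by finitely many Duhamel iterations. These cost polynomial factors in $\beta$ and $g^{\pm1}$. It\^o's formula also gives uniqueness. The decay follows from $\|\beta_x\|\ge\|\beta\|/(\|g_x\|\|g_x^{-1}\|)$, because $\sup_x\|g_x^{\pm1}\|$ has all moments. $\square$

By uniqueness,
\begin{equation}\label{covF}
F_x(\sfl Q\sfr;b,\tb)=F_x(Q;\sfr b\sfr^{-1},\sfl^{-1}\tb\,\sfl)
\end{equation}
for $\sfl,\sfr$ as above, for unitary ff-blocks on either side, and for all supermatrices $\sfl,\sfr$ with body $1$.

Let $\mathcal V(\zeta)$ be the Vandermonde determinant and $c_k=\pi^{-k(k+1)/2}/\prod_{j<k}j!$. We define
\begin{equation}\label{rho}
\rho_k^t(\zeta)=c_k|\mathcal V(\zeta)|^2\int dT\,dU\,d\gamma\,d\tilde\gamma\;F_1(1;b,\tb),
\qquad \beta=\hat\zeta+T,\quad\beta'=\hat\zeta,\quad\beta''=U^*\hat\zeta^*U,
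\end{equation}
where $T$ is strictly upper triangular.

Continuity follows from Lemma \ref{l:FK}. Rigid motions of the $\zeta_i$ do not change $V$, because $\Str b=\Str\tb=0$. For $k=1$ one has $F_x=1-x\gamma\tilde\gamma P/U$, so $\rho_1^t=1/\pi$. For $t=0$ we have $F_1(1)=e^{-\Str b\tb}$, and the Harish-Chandra--Itzykson--Zuber formula gives
\[
\rho_k^0=\pi^{-k}e^{-\sum|\zeta_i|^2}\det[e^{\zeta_i\bar\zeta_j}].
\]
This proves all assertions of Theorem \ref{t:1} except the convergence.

\subsection{Construction of $H$ along the band}
For $s\in[0,N]$ we define $n\times n$ matrices $H_s$ and $D_s$, where $n=\lfloor s\rfloor$. The matrix $D_s$ is diagonal, and $w=w_s=\Tr D_s$. At each positive integer time we replace $H_s$ by $H_s\oplus0$ and $D_s$ by $D_s\oplus1$. Between integer times
\[
dD=-W^{-2}wD\,ds,\qquad dH_s=W^{-1}D^{1/2}\,d\Xi\,D^{1/2},
\]
where the entries of $\Xi$ are independent standard complex Brownian motions. Then $w_{n+1}=1+q_nw_n$ with $q_n=W^2/(W^2+w_n)$, so $w_s\asymp\min(s,W)$ for $s\geq1$. For $\eta\in\mathbb C$ put
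\[
X(\eta)=X_s(\eta)=D^{-1/2}(H_s-z-\eta/\sqrt N)D^{-1/2},\qquad dX=W^{-2}wX\,ds+W^{-1}d\Xi .
\]
For matrix arguments we write
\[
X(b)=X(0)\otimes1-N^{-1/2}D^{-1}\otimes b,\qquad X^\dagger(\tb)=X(0)^*\otimes1-N^{-1/2}D^{-1}\otimes\tb .
\]
Our observable depends on two further supermatrices $A,B$:
\begin{equation}\label{Psi}
\Psi_s(A,B;b,\tb)=\Sdet\mat{A}{-iX^\dagger(\tb)}{-iX(b)}{B}^{-1}
=\Sdet A^{-n}\,\Sdet\big(B+X(b)A^{-1}X^\dagger(\tb)\big)^{-1}.
\end{equation}
It satisfies
\begin{equation}\label{covP}
\Psi(\sfl A\sfr,\sfr^{-1}B\sfl^{-1};b,\tb)=\Psi(A,B;\sfr b\sfr^{-1},\sfl^{-1}\tb\,\sfl).
\end{equation}

\begin{proposition}\label{p:flow}
(i) The matrix $H$ has the law of $H_N+w_N^{-1/2}D_N^{1/2}\Xi D_N^{1/2}$, where $\Xi$ is an independent standard Ginibre matrix.

(ii) Between integer times, $\mathcal Z_s=e^{w\Str AB}\,\E\Psi_s$ satisfies $\partial_s\mathcal Z=-W^{-2}\bD\mathcal Z$. At integer times it is multiplied by
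\[
e^{\Str AB}\Sdet(AB+AZA^{-1}\tilde Z)^{-1},\qquad Z=z+b/\sqrt N,\quad\tilde Z=\bar z+\tb/\sqrt N .
\]
\end{proposition}

\textit{Proof.} (i) Completing squares from the left gives
\[
(\phi,J^{-1}\phi)=\sum_{n<N}(W^2+w_n)(\phi_n-q_n\phi_{n+1})^2+w_N\phi_N^2 .
\]
Hence $J=\sum_{n<N}(W^2+w_n)^{-1}h^n(h^n)^T+w_N^{-1}h^N(h^N)^T$, where $h^n_j=q_j\cdots q_{n-1}\mathbf 1_{j\le n}$ is the diagonal of $D_n$. The $n$th term of the sum is the variance that the flow adds during $[n,n+1]$.

(ii) Let $\Phi,\lambda$ be row vectors in $\mathbb C^n\otimes\mathbb C^{k|k}$. Then
\begin{equation}\label{gauss}
\Psi=\int d\Phi\,d\lambda\,\exp\big\{-\lambda A\tilde\lambda-\Phi B\tilde\Phi+i\Phi X(b)\tilde\lambda+i\lambda X^\dagger(\tb)\tilde\Phi\big\}.
\end{equation}
Therefore $\sum_{jl}\partial_{X_{jl}}\partial_{\bar X_{jl}}\Psi=-\bD\Psi$. A dilation of $X$ acts on $\Psi$ as the inverse dilation of $(A,B)$. Let $\mathcal E$ be the Euler operator in $(A,B)$. It\^o's formula gives $\partial_s\E\Psi=-W^{-2}(\bD+w\mathcal E)\E\Psi$. Now use $dw=-W^{-2}w^2ds$ and
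\[
e^{-w\Str AB}\,\bD\,e^{w\Str AB}=\bD+w\mathcal E+w^2\Str AB .
\]
The jump is read off from (\ref{Psi}). We use these identities only for Taylor coefficients at positive scalar $A,B$. Those grow polynomially in $X$, so all the expectations exist. $\square$

\subsection{Analysis of $X_s$ and $\Psi_s$}
Set
\[
\psi(\eta,y)=\log\det(XX^*+y)-wy,\qquad \psi_m=\partial_y^m\psi\big|_{y=u},\qquad \partial=\partial_\eta .
\]
Let $\Pi(\eta)$ be the orthogonal projection onto the row space of $\cA^\circ(\eta)=(\sqrt u,X(\eta))$. Let $P_1$ be the projection onto the first $n$ of the $2n$ coordinates. With $g_m=\Tr(XX^*+u)^{-m}=u^{-m}\Tr(P_1\Pi)^m$, we have $\psi_1=g_1-w$ and $|\psi_m|=(m-1)!\,g_m$ for $m\ge2$. We also need
\begin{equation}\label{K}
K=\partial\bar\partial\psi\big|_{y=u}=\|\partial\Pi\|^2=\frac uN\big\|(XX^*+u)^{-1/2}D^{-1}(X^*X+u)^{-1/2}\big\|^2 .
\end{equation}

Since $\sum_{jl}\partial_{X_{jl}}\partial_{\bar X_{jl}}\psi=y\,(\Tr(XX^*+y)^{-1})^2$, between integer times
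\begin{equation}\label{dpsi}
d\psi=W^{-2}\big(y(\partial_y\psi)^2+2wn\big)ds+\text{martingale}.
\end{equation}
At integer times $\psi$ increases by $\log(y+|z+\eta/\sqrt N|^2)-y$. The drifts of $\psi_1$, $\psi_2$ and $\psi_m$ ($m\geq3$) are therefore $W^{-2}$ times, respectively,
\begin{equation}\label{drifts}
(\psi_1+2u\psi_2)\psi_1,\qquad 2u\psi_2^2+\psi_1(4\psi_2+2u\psi_3),\qquad
2mu\psi_2\psi_m+\psi_1(2m\psi_m+2u\psi_{m+1})+p_m,
\end{equation}
where $p_m$ is a quadratic form in $\psi_2,\dots,\psi_{m-1}$.

Let $\bar\psi_m$ solve these equations at $\eta=0$ without the martingales. Then $\bar\psi_1=0$, $-\bar\psi_2\asymp\min(s,W)$ and $\bar\psi_m=O(W)$. The Riccati equation for $\bar\psi_2$ gives
\begin{equation}\label{psi2}
\bar\psi_2=-W/\sqrt{2u}+O(1)\qquad\text{for }s\ge W\log^2W .
\end{equation}
Fix a large $m_0=m_0(k)$ and set
\[
\cR_s=2+\sum_{m\le m_0}|\psi_m-\bar\psi_m|_{\eta=0}+\int_{|\eta|<R_0+1}\Big(K^2+\sum_{m\le m_0}|\partial\psi_m|^4\Big)d^2\eta .
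\]

\begin{lemma}\label{l:mom}
For every $p$ we have $\sup_{s\le N}\E\,\cR_s^p\le C_p$.
\end{lemma}

\textit{Proof.} Fix $\eta$. The gradient of $g_m$ in $X$ is a polynomial in the blocks of $\Pi$. Together with (\ref{K}) this gives
\[
\|\nabla_X\psi_m\|^2\le Cg_1,\quad \|\partial\nabla_X\psi_m\|^2+\|\bar\partial\nabla_X\psi_m\|^2\le CK,\quad |\partial\psi_m|^2\le Cg_1K,\quad |\partial_uK|+\|\nabla_XK\|\le CK .
\]
Also $K\le e^{CW}$, because $\|D^{-1}\|_{\rm op}\le e^{CN/W}$.

The jumps of $\psi_m-\bar\psi_m$ and $\partial\psi_m$ are deterministic and $O(W^{-1})$. Those of $K$ are deterministic and $O(W^{-2})$. After subtracting sawtooth functions, we may treat these jumps as drifts.

We use the following consequence of It\^o's formula for $|\xi|^p$. Let $d\xi=(-a\xi+f)ds+dM$ with $\xi_0=0$ and $d\langle M\rangle=q\,ds$. Suppose $a\ge-C/W$ always, and $a\ge c/W$ for $s\ge W$. Then
\begin{equation}\label{OU}
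\sup_s\|\xi\|_{L^p}\le CW\sup_s\|f\|_{L^p}+C\sqrt{pW}\sup_s\|q\|_{L^{p/2}}^{1/2}.
\end{equation}

Let $\tau$ be the first time at which $|\psi_1|\ge W^{2/3}$ or $|\psi_2-\bar\psi_2|\ge W^{3/4}$. Before $\tau$ we have $g_m\le CW$, and $\psi_2\le-cW$ for $s\ge W$. After $\tau$ we continue the processes by pure damping.

Apply (\ref{OU}) and (\ref{drifts}) first to $\psi_1$ and then to $\psi_2-\bar\psi_2$. Both have $L^p$ norms at most $C\sqrt p$. A union bound over unit time intervals then gives $\mathbf P(\tau\le N)\le e^{-cW^{4/3}}$. This beats the deterministic bound $e^{CW}$, so we may ignore the event $\tau\le N$. Induction on $m$ bounds all moments of $\psi_m-\bar\psi_m$.

Differentiating (\ref{dpsi}) in $\eta$ shows that $K$ and $\partial\psi_1$ have the drifts
\[
2uW^{-2}\big(|\partial\psi_1|^2+\psi_1\partial_uK\big)+O(W^{-2}),\qquad
2W^{-2}\big((\psi_1+u\psi_2)\partial\psi_1+u\psi_1\partial\psi_2\big)+O(W^{-1}).
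\]
Put $\mathcal L=1+K+C_0|\partial\psi_1|^2/W$. For large $C_0$ and $s\ge W$, the damping of $\partial\psi_1$ absorbs the term $2uW^{-2}|\partial\psi_1|^2$. For $s\le W$ that term is at most $CK/W$. Using $|\partial\psi_2|^2\le CWK$, we obtain
\[
d\mathcal L\le C\big(W^{-2}(1+|\psi_1|)+W^{-1}\mathbf 1_{s\le W}\big)\mathcal L\,ds+dM,\qquad d\langle M\rangle\le CW^{-2}\mathcal L^2ds .
\]
Since $N\le CW^2$ and $\psi_1$ has Gaussian tails, $\log\mathcal L$ has bounded exponential moments of every order. So $K$ has bounded moments.

Finally, by (\ref{drifts}), $\partial\psi_m$ satisfies an equation of the type (\ref{OU}) with $q\le CW^{-2}K$ and
\[
|f|\le CW^{-1}\Big(1+\sum_{l<m}|\partial\psi_l|\Big)+CW^{-2}|\psi_1|\sqrt{WK}.
\]
Induction on $m$ and integration over $\eta$ complete the proof. $\square$

\medskip
For $\beta$ with eigenvalues $\zeta_i$, let
\[
M(\beta)=X(\beta)X(\beta)^*+u,\qquad \Psi^+(\beta)=\det M(\hat\zeta)/\det M(\beta).
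\]
The quantity $\Psi^+$ is invariant under unitary conjugation of $\beta$, so we may take $\beta=\hat\zeta+T$. Replacing $T_{ij}$ by $a^{j-i}T_{ij}$ with $a>0$ conjugates $\beta$ by a diagonal matrix. This multiplies each maximal minor of $(\sqrt u,X(\beta))$ by a power of $a$. For a nonzero minor the power is nonnegative, since the minor is a polynomial in $a$. By the Cauchy--Binet formula,
\begin{equation}\label{le1}
\Psi^+\text{ is nonincreasing in }a,\qquad\text{and}\qquad 0<\Psi^+\le1 .
\end{equation}

Below, $\Lambda$ denotes a quantity $(\cR_s\lb)^C$. The exponent depends only on $k$ and may change from line to line.

\begin{lemma}\label{l:smooth}
For an admissible pair, let
\[
\Upsilon(\rho,\xi,\tilde\xi)=\frac{\Psi(1,u+\rho;\,e^\xi be^{-\xi},\,e^{\tilde\xi}\tb e^{-\tilde\xi})}{\Psi(1,u+\rho;0,0)}.
\]
If the even parts of $\rho,\xi,\tilde\xi$ have norm at most $\min(\Lambda^{-1},W^{-1/4})$, then $\Upsilon$ and its derivatives of order at most $6$ are bounded by $\Lambda\Psi^+(\beta)$. Moreover,
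\begin{equation}\label{Pi}
\Big\|\cA^{\circ\dagger}(\tb)\big(\cA^\circ(b)\cA^{\circ\dagger}(\tb)\big)^{-1}\cA^\circ(b)-\Pi(0)\otimes1\Big\|\le\Lambda\qquad\text{if }\beta''=\beta'^* .
\end{equation}
\end{lemma}

\textit{Proof.} \textit{Change of frame.} By Morrey's inequality, $\Pi$ and $\psi_m$ are H\"older continuous in $\eta$, with exponent $1/2$ and constant $C\cR^{1/4}$. Let $\mathcal U$ be the union of the disks of radius $c/\cR$ about the $\zeta_i$. Let $\cA_0$ have orthonormal rows spanning the row space at $\eta=0$.

In each component of $\mathcal U$ pick a point $\eta_1$, and an orthonormal frame $\cA_1$ at $\eta_1$ with $\cA_1\cA_0^*\ge0$. On that component let $\cA(\eta)$ be the frame of the row space determined by $\cA(\eta)\cA_1^*=1$. It is holomorphic in $\eta$, and
\[
\|\cA-\cA_1\|\le1,\qquad (\cA-\cA_1)\cA_1^*=0,\qquad \|\cA_1-\cA_0\|\le\|\Pi(\eta_1)-\Pi(0)\|\le\Lambda .
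\]
Write $\check\cA=\cA-\cA_0$. Define $\cA(b)$ by the Cauchy integral over the boundary of the union of the disks of half the radius. On this contour $\|(\eta-b)^{-1}\|\le\Lambda$. Define $\cA^\dagger(\tb)$ in the same way from $\cA(\bar\eta)^*$.

We have $\cA^\circ=\mathsf N\cA$ with $\mathsf N$ holomorphic and invertible. Since $b$ is block triangular and its two diagonal blocks have the same spectrum, $\Sdet\mathsf N(b)=1$. The same holds for conjugates of $b$, and for $\tb$. Hence, omitting the conjugations from the notation,
\begin{equation}\label{Ups}
\Upsilon=\Sdet\Big[(1+S\otimes\rho/u)^{-1}\cA(b)(1+P_1\otimes\rho/u)\cA^\dagger(\tb)\Big]^{-1},\qquad S=\cA_0P_1\cA_0^* .
\end{equation}
The matrix $\cA(\beta)$ has a right inverse of norm at most $\Lambda$, obtained by applying the locally constant function $\cA_1^*$ to $\beta$. The same holds for $\beta'$. The first matrix in (\ref{Pi}) does not depend on the frame, and $\|\check\cA(b)\|\le\Lambda$. This proves (\ref{Pi}).

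\textit{Traces.} We claim that for $m<m_0$ and $\eta\in\mathcal U$,
\begin{equation}\label{traces}
|\Tr S^m\check\cA\cA_0^*|+|\Tr S^m\check\cA P_1\cA_0^*|\le\Lambda .
\end{equation}
The matrix
\[
\check\cA\cA_0^*=(\cA_1\cA_0^*-1)+(\cA-\cA_1)(\cA_0-\cA_1)^*
\]
has trace norm at most $\Lambda$. This bounds the first term.

Write $\Pi_0=\Pi(0)$. Then $\check\cA(1-\Pi_0)=\cA_0\Pi(1-\Pi_0)+\check\cA(\Pi-\Pi_0)(1-\Pi_0)$. So the second trace equals $\Tr\Pi(\eta)\mathsf T(0)+O(\Lambda)$, where $\mathsf T=(1-\Pi)(P_1\Pi)^{m+1}$. The function $\Tr\Pi(\eta)\mathsf T(0)$ vanishes at $\eta=0$. Since $\Pi\,d\Pi\,(1-\Pi)=\partial\Pi\,d\eta$, its differential is
\[
\Tr\,d\Pi\,\mathsf T(\eta)+O(\|d\Pi\|\,\|\Pi-\Pi_0\|)=\frac{u^{m+1}}{m+1}\,\partial g_{m+1}\,d\eta+O(\Lambda\sqrt K\,|d\eta|).
\]
Morrey's inequality now gives (\ref{traces}).

\textit{Determinants.} Write the matrix in (\ref{Ups}) as $\diag(M_{\rm b},M_{\rm f})+\mathsf K$. Here $M_{\rm b}=\cA(\beta)\cA(\beta)^*$ and $M_{\rm f}=\cA(\beta')\cA^\dagger(\beta'')$, and $\mathsf K$ vanishes when $\rho,\xi,\tilde\xi,\gamma,\tilde\gamma$ do. The derivatives of $\mathsf K$ have norm at most $\Lambda$.

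Their partial traces over $\mathbb C^n$ are also at most $\Lambda$. To see this, expand $(1+S\otimes\rho/u)^{-1}$ in powers of $S$. Terms quadratic in $\check\cA$ are trace class. Linear terms with $m<m_0$ are covered by (\ref{traces}). The remaining terms are at most $\sqrt N\Lambda$ times a high power of $W^{-1/4}$.

We have $\|M_{\rm b}-1\|+\|M_{\rm f}-1\|+\|M_{\rm b}^{-1}\|_{\rm op}\le\Lambda$, and $\det M_{\rm b}^{-1}\le\Psi^+$. Expanding the logarithm, we find that $\det(M_{\rm b}+\mathsf K_{\rm bb})^{-1}$ and its derivatives are at most $\Lambda\Psi^+$.

The other factor of $\Upsilon$ is $\det(M_{\rm f}+\mathsf K')$, where $\mathsf K'=\mathsf K_{\rm ff}-\mathsf K_{\rm fb}(M_{\rm b}+\mathsf K_{\rm bb})^{-1}\mathsf K_{\rm bf}$. The derivatives of $\mathsf K'$ have norm and trace at most $\Lambda$. The matrices $\beta',\beta''$ are normal, and $\cA\cA^*-1\geq0$ has trace at most $1$. So $M_{\rm f}M_{\rm f}^*\le1+\mathsf E$ with $\mathsf E\ge0$ and $\Tr\mathsf E\le C$. For any numerical matrix $L$ whose norm and trace are at most $\Lambda^{-1}$, it follows that
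\[
|\det(M_{\rm f}+L)|^2\le\exp\big\{\Tr\mathsf E+2\operatorname{Re}\Tr M_{\rm f}^*L+\|L\|^2\big\}\le C .
\]
By Cauchy's estimates, the multilinear derivatives of this determinant in the directions of the coefficients of $\mathsf K'$ are at most $\Lambda$. $\square$

\section{Proof of Theorem \ref{t:1}}\label{s:3}
For an admissible pair, set
\[
f_s(Q)=\E\Psi_s(1,u;b,Q^{-1}\tb Q),\qquad m_s(\beta)=\E\Psi_s^+(\beta).
\]
Then $f_0=1$, and $f_s$ satisfies (\ref{covF}). Also $m_s=f_s(1)$ when $\gamma=\tilde\gamma=0$ and $\beta''=\beta'^*$.

Let $\ell=W\log^2W$. We write $\cO(a)$ for a quantity that, for all $\delta,p>0$, is bounded by
\[
C_{\delta,p}\,a\,\lb^C\Big(W^\delta\max_{s-3\ell\le s'\le s+1}m_{s'}(\beta)+W^{-p}\Big).
\]
By Lemma \ref{l:mom} and (\ref{le1}), $\E[\Lambda\Psi_s^+]=\cO(1)$.

\begin{lemma}\label{l:eq}
At $Q=1$ we have $N(f_{n+1}-f_n)=\bA f_n+\cO(W^{-1})$ for $n\ge4\ell$. For smaller $n$ the same holds with $\cO(1)$. Consequently, for every $\delta>0$,
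\begin{equation}\label{fF}
|f_N(1)-F_1(1)|\le C_\delta W^{-1+\delta}\lb^C .
\end{equation}
\end{lemma}

\textit{Proof.} Use the coordinates $A=Qy^{1/2}$, $B=y^{1/2}Q^{-1}$, where $y=BA=u+\rho$. We regard all functions as Taylor series in $\rho$. Let $\Omega=\E e^{-\Str\psi(0,y)}$ be the value of $\mathcal Z$ at $b=\tb=0$. Write
\[
\cY=\mathcal Z/\Omega=f+\cY_1+\cY_2+\cdots,
\]
where $\cY_j$ is homogeneous of degree $j$ in $\rho$. The deterministic part of $\psi$ cancels in this ratio. So by Lemmas \ref{l:mom} and \ref{l:smooth}, the derivatives of $\cY$ of order at most $6$ at $Q=1$, $\rho=0$ are $\cO(1)$.

The gradient of $-\log\Omega$ in $y$ is $\Gamma=\E[\partial_y\psi(0,y)\,e^{-\Str\psi}]/\Omega$. It commutes with $y$, and its Taylor coefficients differ by $O(1)$ from those of $\bar\psi_2\rho+\frac12\bar\psi_3\rho^2+\cdots$. The vector field $(\dot A,\dot B)=(A\Gamma,\Gamma B)$ fixes $Q$ and moves $y$ with velocity $2y\Gamma$. Since $\Omega$ solves the same equation as $\mathcal Z$, Proposition \ref{p:flow} gives
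\begin{equation}\label{dY}
\partial_s\cY=W^{-2}\big(-\bD\cY+\partial_{2y\Gamma}\cY\big),
\end{equation}
where the last term is a directional derivative in $y$.

To first order at $Q=1$, $\rho=0$, the increments of $A$ and $B$ are $\rho/(2\sqrt u)\pm\sqrt u\,\xi$, where $Q=e^\xi$. Second order terms do not contribute, because $\Delta_\xi\xi^2=\Delta_\rho\rho^2=0$. Hence
\begin{equation}\label{Dsad}
-\bD=\frac1{4u}\Delta_Q-u\Delta_\rho\qquad\text{at }\rho=0 .
\end{equation}

Put $v=\bar zb+z\tb$. Then $\Str v=0$ and $\Str v^2=2|z|^2V$ at $Q=1$. At integer times and $Q=1$, the function $\cY$ is multiplied by
\begin{equation}\label{jump}
1-N^{-1/2}\Str\big((1+\rho)^{-1}v\big)+O(\lb^C/N).
\end{equation}
At $\rho=0$ this factor is, more precisely,
\[
1-N^{-1}\big(V-\tfrac12\Str v^2\big)+O(\lb^CN^{-3/2})=1-uV/N+O(\lb^CN^{-3/2}).
\]
In particular, $f$ and $\Delta_Qf$ change by $\cO(W^{-2})$ per unit time. This proves the claim for small $n$.

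Let $\kappa=\sqrt{2u}/W$ and $a=1/(\kappa\sqrt N)$. For $n\ge\ell$, the terms of degree one in (\ref{dY}) and (\ref{jump}), together with (\ref{psi2}), give
\[
\cY_1(n+1)=(1-\kappa)\cY_1(n)+N^{-1/2}\Str(\rho v)\,f+\cO(W^{-2}).
\]
Iterating over $\ell$ steps, we get $\cY_1=a\Str(\rho v)f+\cO(W^{-1})$ for $n\ge2\ell$.

Now apply $\Delta_\rho$ to the terms of degree two. This kills every term that is a linear function of $\rho^2$, and leaves
\[
\Delta_\rho\cY_2(n+1)=(1-2\kappa)\Delta_\rho\cY_2(n)+2aN^{-1/2}(\Str v^2)f+\cO(W^{-2}).
\]
So $\Delta_\rho\cY_2=a^2(\Str v^2)f+\cO(W^{-1})$ for $n\ge4\ell$.

At $\rho=0$, $\Gamma$ is a bounded scalar. Since $\Str v=0$, the term $\partial_{2y\Gamma}\cY$ is $\cO(W^{-1})$ there. Therefore
\[
f_{n+1}-f_n=\frac{\Delta_Qf}{4uW^2}-\frac{2u|z|^2a^2}{W^2}Vf-\frac uNVf+\cO(W^{-3}).
\]
We have $2ua^2/W^2=1/N$ and $u+|z|^2=1$, so the right side is $N^{-1}\bA f+\cO(W^{-3})$.

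By covariance the same equation holds at every $Q$, with $\beta$ replaced by $g\beta g^{-1}$ in the error. Interpolate $f_n$ linearly in $x=n/N$. Duhamel's formula, (\ref{FK}) and $m_s\le1$ then give (\ref{fF}). $\square$

\begin{lemma}\label{l:dec}
For all $\delta,p>0$ we have $m_N(\beta)\le C_{\delta,p}W^{-p}$ whenever $\|\beta\|\ge W^\delta$.
\end{lemma}

\textit{Proof.} We may take $\delta$ small. Let $\mu(x,\delta)$ be the supremum of $m_s(\beta)$ over $s\ge xN$ and $\|\beta\|\ge W^\delta$. By (\ref{le1}), it suffices to consider $\|\beta\|=W^\delta$.

Apply Duhamel's formula and (\ref{FK}) over the last $hN$ steps before $s$, with $h>0$ fixed. Except on an event whose probability is smaller than any power of $W^{-1}$, the norm $\|\beta_{x'}\|$ stays in $[W^{\delta/2},W^{2\delta}]$. The initial term then carries the factor $e^{-hW^\delta/2}$. The errors of Lemma \ref{l:eq} give, for $x>2h$,
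\[
\mu(x,\delta)\le W^{-1/2}\mu(x-2h,\delta/2)+CW^{-p}.
\]
Iterate this $\lceil2p\rceil$ times with a small $h$, and use $\mu\le1$. $\square$

\begin{lemma}\label{l:KR}
Conditionally on $H_N$, the $k$-point function of the rescaled eigenvalues is $c\,|\mathcal V(\zeta)|^2\int r(\hat\zeta+T)\,dT$, where $c$ depends only on $k$ and
\begin{equation}\label{r}
r(\beta)=\int d\gamma\,d\tilde\gamma\,dY\,dG\,d\varsigma\,d\tilde\varsigma\;e^{w\Str AB}\,\Psi_N(A,B;b,\tb),\qquad
A=\mat100G,\quad B=\mat{u+iY}{\varsigma}{\tilde\varsigma}{G^*}.
\end{equation}
Here $w=w_N$, $\beta'=\beta''^*=\hat\zeta$, $Y$ is Hermitian, $G$ is complex, and $\varsigma,\tilde\varsigma$ are odd.

The $k$-tuples of eigenvalues that correspond to $\|\beta\|>N^3$ contribute less than any power of $W^{-1}$ to the unconditional factorial moments.
\end{lemma}

\textit{Proof.} By Proposition \ref{p:flow}(i), the rescaled eigenvalues are the zeros of $\det(X(\eta)+w^{-1/2}\Xi)$. They are almost surely simple. Their $k$-element subsets correspond to the solutions of
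\[
(X(0)+w^{-1/2}\Xi)^T\phi=N^{-1/2}D^{-1}\phi\beta,
\]
where $\phi$ is an $N\times k$ matrix of rank $k$, taken modulo $GL_k$. The left side is a nondegenerate Gaussian field.

By the Kac--Rice formula \cite[Theorems 6.2, 6.4]{AW}, the intensity of solutions is the Gaussian density at zero times the conditional expectation of the squared modulus of the complex Jacobian. Normalize $\phi^*\phi=w$. The Jacobian is then taken in $\beta$ and in the variations of $\phi$ orthogonal to $\phi$.

In a basis where $\beta$ is triangular, the Jacobian matrix is block triangular. So the $\beta$ that multiplies the variation of $\phi$ may be replaced by $\hat\zeta$. Write the Jacobian and its conjugate as Berezin integrals. The odd partners of the variations of $\beta$ are $\gamma,\tilde\gamma$, and those of $\phi$ complete it to a supervector $\Phi$.

Represent the delta function of the equation as a Fourier integral over $\lambda$, and average over $\Xi$. Regard $\Phi,\lambda$ as $N\times(k|k)$ matrices, and put $\mathsf P=\tilde\Phi\Phi$. We obtain
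\[
\int d\gamma\,d\tilde\gamma\,d\Phi\,d\lambda\;\delta(\mathsf P_{\rm bb}-w)\,\delta(\mathsf P_{\rm bf})\,\delta(\mathsf P_{\rm fb})\,
\exp\big\{i\Phi X(b)\tilde\lambda+i\lambda X^\dagger(\tb)\tilde\Phi-w^{-1}\Str\tilde\lambda\lambda\,\mathsf P\big\}.
\]
The three delta functions are Fourier integrals over $Y$, $\varsigma$ and $\tilde\varsigma$. On their support, the only quartic term left is $w^{-1}\Tr(\tilde\lambda\lambda)_{\rm ff}\mathsf P_{\rm ff}$. We linearize it by a Gaussian integral with weight $e^{-w\Tr GG^*}$. Now (\ref{gauss}) gives (\ref{r}).

The even delta function, the odd ones and the $G$-integral produce the factors $w^{k^2}$, $w^{-2k^2}$ and $w^{k^2}$, which cancel. The Schur decomposition of $\beta$ has Jacobian $c|\mathcal V|^2$. This gives the stated formula.

Finally, $z+\beta/\sqrt N$ is a compression of $D^{1/2}H^TD^{-1/2}$. For $j\le l$ we have $J_{jl}=J_{ll}h_j^N/h_l^N$, so the entries of this matrix have variance at most $1$. Hence $\|\beta\|\le N^3$ for all solutions, except with exponentially small probability. There are at most $N^k$ tuples. $\square$

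\medskip
\textit{Proof of Theorem \ref{t:1}.} Fix a small $\delta>0$. We restrict to the event on which $\cR_N\le W^\delta$ and the last $m_0$ rows of $X(0)$ have norm at most $N$. The entries of those rows have bounded variance. So by Lemma \ref{l:mom}, the complement has probability smaller than any power of $W^{-1}$. It contributes negligibly, because there are at most $N^k$ tuples. We may also assume $\|\beta\|\le N^3$.

\textit{Step 1: a global bound.} Let $\mathcal H(A,B)$ be the $2\times2$ block matrix in (\ref{Psi}), and let $\mathcal H_0=\mathcal H(1,u)$. Then
\[
\Psi(A,B)=\Psi(1,u)\,\Sdet\big(1+\mathcal H_0^{-1}\diag(A-1,B-u)\big)^{-1}.
\]
The first factor is at most $N^C\Psi^+$ by Lemma \ref{l:smooth}. The blocks of $\mathcal H_0^{-1}$ are linear in those of the projection in (\ref{Pi}), so they are at most $N^C$. The bosonic part of $\mathcal H(A,B)$ has real part at least $u$.

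Therefore each Grassmann coefficient of $\Psi(A,B)$ is bounded by $N^C(1+\|Y\|+\|G\|)^C|\det(M(\beta)+iY)|^{-1}$ times a derivative of bounded order of $\det(\mathcal H_{\rm f}+\mathcal H_{0,\rm f}L)$ at $L=0$. Here the subscript f denotes the body of the fermionic part.

We bound these derivatives by Cauchy's estimate on $\|L\|_{\rm op}\le N^{-C}$. Put $\epsilon=N^{-2}$. Fischer's inequality for the two block rows gives
\[
|\det(\mathcal H_{\rm f}+\mathcal H_{0,\rm f}L)|^2\le C\det\big(X(\hat\zeta)^*X(\hat\zeta)+GG^*+\epsilon\big)\det\big(X(\hat\zeta)X(\hat\zeta)^*+G^*G+\epsilon\big).
\]

For Hermitian $\rho$ put $\mathsf x=M^{-1/2}(1\otimes\rho)M^{-1/2}$. Here $M$ is $M(\hat\zeta)$, or its analogue with $X^*X$, or $M(\beta)$ with $\|\beta\|\le W^\delta$. By (\ref{Pi}), $M^{-1}$ differs from its value at $\beta=0$ by $W^{C\delta}$ in norm. Also $g_2\asymp W$. Hence
\[
\Tr\mathsf x^2\ge cW\|\rho\|^2,\qquad \|\mathsf x\|_{\rm op}\le C\|\rho\|.
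\]
In the first two cases we also have $\Tr\mathsf x=w\Tr\rho+O(W^{C\delta}\|\rho\|)$.

Apply $\log(1+x)\le x-x^2/(2+2|x|)$ with $\rho=G^*G+\epsilon-u$ and with $\rho=GG^*+\epsilon-u$. The terms $w\Tr\rho$ cancel against $e^{w\Str AB}$. With $d=\|G^*G-u\|$, we find that the integrand of (\ref{r}) is at most
\begin{equation}\label{glob}
N^C(1+\|Y\|+\|G\|)^C\,\Psi^+(\beta)\;e^{-cW\min(d,d^2)+W^{C\delta}d}\;\big|\det\big(1+iM(\beta)^{-1/2}YM(\beta)^{-1/2}\big)\big|^{-1}.
\end{equation}

If $\|\beta\|\le W^\delta$, the last factor is at most $(1+c\|Y\|^2)^{-cW}$, by the two bounds on $\mathsf x$. For all $\|\beta\|\le N^3$ it is at most $\min\{1,(N^C/\|Y\|)^{m_0}\}$. This follows from the min--max principle, because $M(\beta)\le N^C$ on the last $m_0$ coordinates. The exponent $C$ does not depend on $m_0$, so (\ref{glob}) is integrable.

Thus $r(\beta)\le N^C\Psi^+(\beta)$. By Lemma \ref{l:dec}, the region $W^\delta\le\|\beta\|\le N^3$ is negligible. For $\|\beta\|\le W^\delta$, we may restrict (\ref{r}) to $\|Y\|+d\le W^{-1/2+C\delta}$.

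\textit{Step 2: the saddle point.} Put $y=BA=u+\rho$ and $G=Uy_{\rm ff}^{1/2}$, so that $dG=c\,dU\,dy_{\rm ff}$. By (\ref{covP}),
\[
\Psi(A,B;b,\tb)=\Psi(1,y;b,A^{-1}\tb A).
\]
The Berezinians of $\varsigma\mapsto\varsigma G$ and $\tilde\gamma\mapsto G^{-1}\tilde\gamma$ cancel. The integrand becomes $e^{-\Str\psi(0,y)}\,\Upsilon$, where $\Upsilon$ is taken at the admissible pair with $\beta''=U^*\hat\zeta^*U$ and at $\tilde\xi=O(\|\rho\|)$.

Rescale both the even and the odd entries of $\rho$ by $W^{-1/2}$. This has Berezinian $1$. Since $\cR_N\le W^\delta$, Taylor expansion and Lemma \ref{l:smooth} turn the integrand into
\[
e^{-\frac12\psi_2\Str\rho^2}\big(\Psi_N(1,u;b,\tb)+O(W^{-1/2+C\delta})\big).
\]
The Gaussian integral over $\rho$ converges, because $\rho_{\rm bb}=iY$ and $\psi_2\asymp-W$. Its value does not depend on $\psi_2$.

Take the expectation and integrate over $\|\beta\|\le W^\delta$. By (\ref{fF}) and the decay of $F_1$, we get (\ref{rho}) with error $O(W^{-1/2+C\delta})$, up to a constant factor that depends only on $k$.

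To identify this factor, apply Lemma \ref{l:KR} to the Ginibre matrix, for which $H_N=0$, $D=1$ and $w=N$. Take $z=0$. In this case $r$ depends on $T$ exactly through $e^{-\|T\|^2}$. Laplace's method gives the same Gaussian integral over $\rho$, multiplied by $e^{-\Str b\tb}$. The limit must be the Ginibre function $\rho_k^0$, so the factor is $1$. $\square$

\section{Proof of Theorems \ref{t:2} and \ref{t:3}}\label{s:4}

\textit{Proof of Theorem \ref{t:2}.} Let $k=2$, and let $\rho^{(x)}$ be given by (\ref{rho}) with $F_x$ in place of $F_1$. By scaling, $\rho^{(x)}(\zeta)=x^2\rho_2^{xt}(\sqrt x\zeta)$. In particular $\rho^{(x)}=O(x^2)$ as $x\to0$. We shall compute $\partial_x^2\rho^{(x)}$.

Let $\mathfrak k_i\cong\mathfrak{gl}(1|1)$ act on the $i$th bosonic and the $i$th fermionic coordinates. Denote its identity by $I_i$ and its fermionic projection by $E_i$. Take
\[
b=\sum_{i=1}^2(\zeta_iI_i+\epsilon_i),\qquad \tb=\sum_{i=1}^2(\bar\zeta_iI_i+\tilde\epsilon_i),
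\]
with nilpotent $\epsilon_i,\tilde\epsilon_i\in\mathfrak k_i$. For a function $f(Q;b,\tb)$, write $f[\epsilon_1,\epsilon_2,\tilde\epsilon_1,\tilde\epsilon_2]$ for the term that is linear in each of the four.

\textit{Step 1: an integral over $\mathcal M$.} Let $\mathbb T$ be the group of positive diagonal bosonic matrices, acting by $Q\mapsto\mathsf tQ\mathsf t$. A slice for this action is given by upper triangular $g$ with unit diagonal.

Take $\epsilon_i=\delta_iE_i$ and $\tilde\epsilon_i=\tilde\delta_iE_i$, and pass from $Q$ to $(\sfr b\sfr^{-1},\sfl^{-1}\tb\,\sfl)$. The Jacobian of $g\mapsto T$ is $\sigma$. The substitution $(\chi,\tilde\chi)\mapsto(\gamma,\tilde\gamma)$ absorbs $\Sdet Q^{-2}$ and produces the factor
\[
\prod_{i,j}(\zeta_i-\zeta_j-\delta_j)(\bar\zeta_i-\bar\zeta_j-\tilde\delta_j)=\sigma^2\delta_1\delta_2\tilde\delta_1\tilde\delta_2+\cdots .
\]
By (\ref{covF}), it follows that
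\[
\rho^{(x)}=c\int_{\mathcal M/\mathbb T}DQ\;F_x[E_1,E_2,E_1,E_2].
\]
For $x>0$ the integrand decays rapidly, so $\int DQ\,\Delta_QF_x=0$. Put $G_x=-\partial_xF_x=e^{x\bA}V$. Then
\begin{equation}\label{d2}
\partial_x^2\rho^{(x)}=c\int_{\mathcal M/\mathbb T}DQ\;(VG_x)[E_1,E_2,E_1,E_2].
\end{equation}

\textit{Step 2: the value at $Q=1$.} Suppose that each $\tilde\epsilon_i$ is a multiple of $I_i$, and that $\epsilon_2=0$. By (\ref{covF}), $F_x$ is then invariant under $\mathfrak k_1\oplus\mathfrak k_2$ on the left and under $\mathfrak k_2$ on the right.

So only the blocks $\xi_{12},\xi_{21}$ of $\xi$ that connect the two copies contribute to $\Delta_QF_x(1)$. The part of $F_x(e^\xi)$ that is bilinear in them is $\mathfrak k_2$-invariant, and hence has the form $\Str(L\xi_{12}\xi_{21})$. Its Laplacian is proportional to $\Str L\cdot\Str I_2=0$. The case $\epsilon_1=0$ is the same. Thus
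\begin{equation}\label{corner}
F_x(1)=e^{-xV(1)}\qquad\text{if }\tilde\epsilon_i\in\mathbb CI_i\text{ and one of }\epsilon_1,\epsilon_2\text{ vanishes.}
\end{equation}

\textit{Step 3: polar coordinates.} Put $\Sigma=I_1-I_2$ and $\nu=\frac14\Str(\Sigma Q^{-1}\Sigma Q)$. This function is invariant under $\mathfrak k_1\oplus\mathfrak k_2$ on both sides. On $\mathsf a=\diag(P,U)$ it equals $m+m'$, where
\[
m=|P_{12}|^2/\det P,\qquad m'=|U_{12}|^2 .
\]
Modulo the diagonal tori, the invariant measure on $(P,U)$ is $dm\,dm'$.

Where $\nu>0$, write $Q=e^{\tilde\vartheta}\mathsf a\,e^{\vartheta}$, with $\vartheta,\tilde\vartheta$ odd elements of $\mathfrak k_1\oplus\mathfrak k_2$. The measure $d\vartheta$ is the invariant measure on the corresponding group modulo its torus. So the Berezinian of these coordinates can be computed at $\vartheta=\tilde\vartheta=0$.

There, the bf-block of $Q$ depends on four odd parameters through $\tilde\vartheta_iU_{ij}+P_{ij}\vartheta_j$. This linear map has determinant
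\[
\pm(U_{11}U_{22}P_{12}P_{21}-U_{12}U_{21}P_{11}P_{22})=\pm\nu\det P\det U .
\]
The fb-block gives the same determinant. Hence
\begin{equation}\label{polar}
DQ=c\,\nu^{-2}\,d\mu(P)\,dU\,d\vartheta\,d\tilde\vartheta .
\end{equation}

Now set all $\epsilon_i,\tilde\epsilon_i$ to zero, so that $V=\sigma\nu$ and $G_x$ is invariant on both sides. By (\ref{polar}), $\Delta_Q$ acts on invariant functions as $\nu^2\operatorname{div}\nu^{-2}\operatorname{grad}$ in $(P,U)$. On functions of $m$ and $m'$ we have
\[
\Delta_P=2\partial_m\,m(1+m)\partial_m,\qquad \Delta_U=2\partial_{m'}\,m'(1-m')\partial_{m'} .
\]
These formulas give $\nu(\Delta_P+\Delta_U)\nu=2|\operatorname{grad}\nu|^2$. Therefore $G_x/\nu$ solves the equation with generator $\bA_++\bA_-$ on $\{\nu>0\}$, with initial value $\sigma$.

By (\ref{corner}), $G_x$ vanishes at $\nu=0$. It is smooth and torus invariant, so $G_x/\nu$ is bounded near $\nu=0$. This set has codimension four and is never hit by Brownian motion in $(P,U)$. The Feynman--Kac formula gives
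\begin{equation}\label{sep}
G_x=\sigma\nu\,(e^{x\bA_+}\mathbf 1)(m)\,(e^{x\bA_-}\mathbf 1)(m').
\end{equation}

\textit{Step 4: the odd integrations.} The key identity is
\begin{equation}\label{socle}
\int d\vartheta_i\;e^{\vartheta_i}E_ie^{-\vartheta_i}=\pm I_i .
\end{equation}
Let $\chi_0$ be a smooth compactly supported cutoff equal to $1$ near $0$. We split (\ref{d2}) using $\chi_0(\nu/\varepsilon)$, and let $\varepsilon\to0$.

In the outer part we use (\ref{polar}). By (\ref{covF}) and (\ref{socle}), the odd integrations replace $[E_1,E_2,E_1,E_2]$ by $[I_1,I_2,I_1,I_2]$. This is the derivative $\partial_{\zeta_1}\partial_{\zeta_2}\partial_{\bar\zeta_1}\partial_{\bar\zeta_2}$, which equals $\mathcal D^2$ on functions of $\sigma$, where $\mathcal D=\partial_\sigma\sigma\partial_\sigma$. By (\ref{sep}), the outer part tends to a constant times
\[
\mathcal D^2\iint\nu^{-2}\,VG_x\,dm\,dm'=\mathcal D^2(\theta_x^+\theta_x^-).
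\]

In the inner part we use the regular coordinates $Q=e^{\tilde\vartheta}\mathsf a\,e^{\mathsf o}$, where $\mathsf o$ consists of the four odd entries of $\xi_{12},\xi_{21}$. The density is smooth and does not depend on $\tilde\vartheta$. Integration over $\tilde\vartheta$ leaves $(VG_x)[E_1,E_2,I_1,I_2]$.

Rescale $\mathsf o$, and the four real even variables transversal to $\{\nu=0\}$, by $\sqrt\varepsilon$. This has Berezinian $1$, and to leading order $\nu$ is a nondegenerate quadratic form in these variables. By torus invariance, the inner part tends to a constant times $(VG_x)[E_1,E_2,I_1,I_2]$ evaluated at $Q=1$.

For $\epsilon_i=\delta_iE_i$ and $\tb=\tilde\zeta_1I_1+\tilde\zeta_2I_2$, we have $V(1)=-\delta_1\tilde\zeta_1-\delta_2\tilde\zeta_2$. By (\ref{corner}), $G_x(1)=V(1)$ to first order in $\delta_1,\delta_2$. So the value in question is $2$.

We have shown that $\pi^2\partial_x^2\rho^{(x)}=c'+c''\mathcal D^2(\theta_x^+\theta_x^-)$, with constants independent of $t,x,\sigma$. At $t=0$,
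\[
\pi^2\rho^{(x)}=x^2(1-e^{-x\sigma}),\qquad \theta_x^+\theta_x^-=x^{-2}(1-e^{-x\sigma}),\qquad \mathcal D^2e^{-x\sigma}=x^2\partial_x^2(x^2e^{-x\sigma}).
\]
Hence $c'=2$ and $c''=1$. By (\ref{Dbound}) below, $\mathcal D^2(\theta^+_x\theta^-_x)$ is bounded as $x\to0$. Integrating twice in $x$ and using $\rho^{(x)}=O(x^2)$ gives (\ref{pair}). $\square$

\medskip
\textit{Proof of Theorem \ref{t:3}.} Write $\Theta^t_x=\theta_x^+\theta_x^-$.

(i) Let $\phi_x=\sqrt{2t}\,B_x+tx$, with $B$ a real Brownian motion. Let $\mathsf m_x=\int_0^xe^{-\phi/2}d\mathsf n$, where $\mathsf n$ is an independent complex Brownian motion of variance $t$ per unit time. The diffusion with generator $t\partial_m\,m(1+m)\partial_m$ is $m_x=e^{\phi_x}|a+\mathsf m_x|^2$, started from $|a|^2$.

The integral over $a\in\mathbb C$ in $\theta^+_x$ is Gaussian. It gives $\theta_x^+=\E[A_x^{-1}e^{-\sigma S_x^+}]$, where
\[
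A_x=\int_0^xe^{\phi},\qquad S_x^+=\min_a\int_0^xe^{\phi}|a+\mathsf m|^2\le A_x\sup|\mathsf m|^2 .
\]
Also $\theta_x^-=\sigma\,\E e^{-\sigma S_x^-}$, where $S_x^-\in[0,x]$ is the time integral of the stationary diffusion on $[0,1]$. We take $S_x^-$ independent of $\phi,\mathsf n$ and put $S=S_x^++S_x^-$.

Jensen's inequality gives $\E A_x^{-1}\le x^{-1}e^{-tx/6}$. Doob's inequality gives $\E\sup|\mathsf m|^2\le4tx$. With $y=\sigma S$,
\[
\mathcal D^2(\sigma e^{-\sigma S})=-S(4-14y+8y^2-y^3)e^{-y}.
\]
Therefore
\begin{equation}\label{Dbound}
|\mathcal D^2\Theta_x^t|\le C\,\E\frac{\min(S,1/\sigma)}{A_x}\le C\min\Big\{1+4tx,\ \frac{e^{-tx/6}}{\sigma x}\Big\}.
\end{equation}
Splitting the integral (\ref{pair}) at $x=6t^{-1}\log t$ proves (i).

(ii) Put $h(\sigma)=\int_0^1(1-x)(\Theta_x^0-\Theta_x^t)\,dx$. Then $\pi^2(\rho_2^0-\rho_2^t)=\mathcal D^2h$. We claim that
\begin{equation}\label{h}
0\le h(\sigma)\le C\sqrt\sigma,\qquad h(\sigma)/\sqrt{t\sigma}\to1\quad\text{as }\sigma\to\infty .
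\end{equation}
By scaling, $x\theta_x^\pm$ is $\theta_1^\pm$ with parameters $t'=xt$ and $\sigma'=x\sigma$. Both diffusions are reversible with respect to $dm$.

Jensen's inequality in time shows that $\theta_1^\pm$ is at most its value at $t'=0$. Jensen's inequality over paths, together with $\E m_{x'}\le e^{2t'}(m_0+t')$, shows that it is at least $e^{-Ct'(1+\sigma')}$ times that value. Since $x^2\Theta_x^0=1-e^{-\sigma'}$, we obtain
\begin{equation}\label{dom}
0\le\Theta_x^0-\Theta_x^t\le C\min(t\sigma,x^{-2}).
\end{equation}
This gives the bounds in (\ref{h}).

Now fix $y=x\sqrt{t\sigma}$ and let $\sigma\to\infty$. In the variable $\mu=\sigma'm$, both generators converge to $y^2\partial_\mu\mu\partial_\mu-\mu$. By Jensen's inequality and reversibility, the contribution of starting points $\mu>\mu_0$ is at most $\sup_{x'}\int e^{-\mu}\,\mathbf P_\mu(\mu_{x'}>\mu_0)\,d\mu$. This is uniformly small for large $\mu_0$. Hence
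\[
x\theta_x^\pm\to\int_0^\infty\frac{e^{-\mu\tanh(y)/y}}{\cosh y}\,d\mu=\frac y{\sinh y}.
\]
By (\ref{dom}) and dominated convergence,
\[
h(\sigma)/\sqrt{t\sigma}\to\int_0^\infty(y^{-2}-\sinh^{-2}y)\,dy=1 .
\]

By Theorem \ref{t:1}, the variance in (ii) converges as $N\to\infty$ to the variance computed from $\rho_1^t$ and $\rho_2^t$. For each $x$, the function $\Theta_x^t(|\zeta|^2)$ is smooth in $\zeta\in\mathbb C$, and $\mathcal D$ acts on it as $\frac14\Delta_{\mathbb R^2}$. Integrating by parts, we find that the limiting variance is the Ginibre variance, which is bounded in $R$, minus
\[
\frac1{16\pi^2}\iint\Delta_{\mathbb R^2}\varphi(\zeta)\,\Delta_{\mathbb R^2}\varphi(\zeta')\,h(R^2|\zeta-\zeta'|^2)\,d^2\zeta\,d^2\zeta' .
\]
By (\ref{h}), we may replace $h$ by $\sqrt t\,R|\zeta-\zeta'|$ with an error $o(R)$. The Fourier transform of $|\zeta|$ is $-2\pi|q|^{-3}$ away from $q=0$. This gives the stated constant. $\square$

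\end{document}
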